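\documentclass{amsart}
\usepackage{amssymb, amsmath, url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{question}{Question}

\newcommand{\dom}{\mathsf{dom}}
\newcommand{\ran}{\mathsf{ran}}
\newcommand{\dens}{\mathsf{dens}}
\newcommand{\cof}{\mathsf{cof}}
\newcommand{\nonm}{\mathsf{non(meager)}}
\newcommand{\covm}{\mathsf{cov(meager)}}
\newcommand{\cofm}{\mathsf{cof(meager)}}
\newcommand{\covn}{\mathsf{cov(null)}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\bbbb}{\mathfrak{b}}
\newcommand{\dddd}{\mathfrak{d}}
\newcommand{\rr}{\mathfrak{rr}}
\newcommand{\subs}{\mathfrak{ss}}

\begin{document}

\title{Non-meager sets, rearrangements and barrelled spaces}
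\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove in $\ZFC$ that the rearrangement number equals $\nonm$, which answers a question of Blass, Brendle, Brian, Hamkins, Hardy and Larson. By the same method, we show that $\nonm$ is the least dimension of an infinite-dimensional normed barrelled space, which settles a problem going back to Saxon and S\'anchez Ruiz. As applications, every infinite-dimensional Banach space of density less than $\nonm$ has an infinite-dimensional separable quotient, and every infinite Boolean algebra with the Nikodym property or the Grothendieck property has size at least $\nonm$.
\end{abstract}

\maketitle

\section{Introduction}

By \emph{series} we mean a series of real numbers indexed by $\omega$. A series is \emph{conditionally convergent} if it converges, but not absolutely. A permutation $p$ of $\omega$ \emph{preserves} a convergent series $\sum_k a_k$ if $\sum_k a_{p(k)}$ converges to the same sum. By Riemann's theorem, no conditionally convergent series is preserved by all permutations. The \emph{rearrangement number} $\rr$ is the least size of a set $P$ of permutations of $\omega$ such that no conditionally convergent series is preserved by all members of $P$. It was introduced in \cite{rearrangement}, where the following bounds were obtained (see Section 2 for the cardinals involved).

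\begin{theorem}[Blass, Brendle, Brian, Hamkins, Hardy, Larson]\label{knownrr}
The inequalities $\max\{\bbbb,\covn\}\leq\rr\leq\nonm$ hold.
\end{theorem}

The authors of \cite{rearrangement} asked whether $\rr<\nonm$ is consistent. The same gap occurs in a problem from functional analysis. A normed space $E$ is \emph{barrelled} if it satisfies the uniform boundedness principle, that is, if every sequence in $E^\ast$ that is bounded at each point of $E$ is bounded in norm. Saxon and S\'anchez Ruiz \cite{ssr1} proved that $\bbbb$ is the least infinite algebraic dimension of a metrizable barrelled space, and they raised the corresponding problem for normed spaces. The best bounds known to us are as follows. The upper bound is from \cite{brianstuart}. The bound $\covn$ was proved there for the classical spaces, and by Sobota \cite{sobotaremark} in general.

\begin{theorem}[Saxon, S\'anchez Ruiz; Brian, Stuart; Sobota]\label{knownbarrelled}
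The least dimension of an infinite-dimensional normed barrelled space lies between $\max\{\bbbb,\covn\}$ and $\nonm$.
\end{theorem}

The gap is a real one, since $\max\{\bbbb,\covn\}<\nonm$ is consistent (see \cite[Chapter 7]{bartoszynskijudah}). Our main results (Theorems \ref{mainrr} and \ref{mainbarrelled}) show that in both problems the upper bound is the exact value. As applications, we improve the known bounds for the separable quotient problem (Corollary \ref{quotient}) and for the Nikodym and Grothendieck properties (Corollary \ref{algebras}).

Our approach resembles the construction of non-meager free sets by Medini, Repov\v{s} and Zdomskyy (see \cite[Lemma 9]{mrz}). They describe a meager set by a partition of $\omega$ and a pattern, they let a non-meager filter select pieces of $\omega$, and they build a single real by copying different patterns on different pieces. Similar steps appear in Lemma \ref{core}, but our patterns will be supplied by a permutation or by a vector. The way in which we merge several patterns is a variant of an argument of Bartoszy\'nski \cite{bartoszynski}, and Lemma \ref{core} is a close relative of the equality $\nonm=\max\{\bbbb,\mathsf{cov}^\ast(\mathcal{ED}_{\mathsf{fin}})\}$ of Hru\v{s}\'ak, Meza-Alc\'antara and Minami \cite{hmm}.

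What connects this lemma to analysis is Bessel's inequality. The bounds involving $\covn$ rest on the fact that a random choice is unlikely to be bad. If one chooses among orthonormal vectors instead, then the \emph{number} of bad choices is bounded, no matter how many choices there are.

\section{Further notation and terminology}

We work in $\ZFC$. ``Almost all'' means ``all but finitely many''. Given $f,g\in\omega^\omega$, we write $f\leq^\ast g$ if $f(n)\leq g(n)$ for almost all $n$. The following cardinals will be used (see \cite{blass}):
\begin{itemize}
\item $\bbbb$ and $\dddd$ are the least sizes of an unbounded and of a cofinal subset of $(\omega^\omega,\leq^\ast)$, respectively.
\item $\nonm$ is the least size of a set that is not meager in $2^\omega$. Any non-empty Polish space without isolated points yields the same cardinal.
\item $\covm$ and $\covn$ are the least numbers of meager sets and of null sets, respectively, that cover $2^\omega$.
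\item $\cofm$ is the cofinality of the meager ideal. It is equal to $\max\{\dddd,\nonm\}$.
\end{itemize}

An \emph{interval partition} is a partition of $\omega$ into non-empty finite intervals, listed in increasing order. Filters on $\omega$ are proper and contain the cofinite sets, and we view them as subsets of $2^\omega$. A \emph{block} is a function from a non-empty finite interval of $\omega$ to $2$. A \emph{word} of length $\ell$ is a sequence $\langle t_0,\ldots,t_{\ell-1}\rangle$ of blocks such that $\max\dom(t_i)<\min\dom(t_{i+1})$ whenever $i+1<\ell$.

Let $W=\langle W_n:n\in\omega\rangle$ be a sequence of finite sets, and let $h\in\omega^\omega$. An \emph{$h$-slalom in $W$} is a function $S$ on $\omega$ such that $S(n)\subseteq W_n$ and $|S(n)|\leq h(n)$ for all $n$. A \emph{selector} for $W$ is a function $w$ such that $\dom(w)$ is an infinite subset of $\omega$ and $w(n)\in W_n$ for all $n\in\dom(w)$. We say that $w$ \emph{evades} a collection $\Ss$ of slaloms if, for each $S\in\Ss$, we have $w(n)\notin S(n)$ for almost all $n\in\dom(w)$.

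Normed spaces are real, \emph{subspace} means linear subspace, and \emph{dimension} means algebraic dimension. We write $\dens(X)$ for the least size of a dense subset of $X$. A complex normed space is barrelled exactly when its underlying real space is, so Theorem \ref{mainbarrelled} also holds for complex scalars.

\section{Preliminaries on meager sets and filters}

The first two results of this section are classical. For Theorem \ref{pattern}, see \cite[Theorem 5.2]{blass}. The two parts of Theorem \ref{filter} are due to Talagrand \cite{talagrand} and Simon respectively (see \cite[Section 9]{blass}).

\begin{theorem}\label{pattern}
For every meager $Y\subseteq 2^\omega$ there are an interval partition $\langle I_j:j\in\omega\rangle$ and $z\in 2^\omega$ such that each $y\in Y$ satisfies $y\upharpoonright I_j=z\upharpoonright I_j$ for only finitely many $j$.
\end{theorem}

\begin{theorem}[Talagrand, Simon]\label{filter}
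A filter $\FF$ is non-meager if and only if, for every interval partition, some member of $\FF$ is disjoint from infinitely many of its intervals. There is a non-meager filter with a base of size $\bbbb$.
\end{theorem}

The next lemma will allow one real to follow several words at once.

\begin{lemma}\label{merge}
Given a list of $m$ words, each of length at least $m$, one can choose a block from each of them so that the chosen blocks have pairwise disjoint domains.
\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Among the first blocks of the given words, choose a block $t$ with $\max\dom(t)$ as small as possible. Discard the word from which $t$ was taken, and delete the first block of every other word. We are left with $m-1$ words of length at least $m-1$, all of whose blocks lie strictly to the right of $t$. Now apply the inductive hypothesis.
\end{proof}

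\section{The rearrangement number}

The goal of this section is Theorem \ref{mainrr}. All the set theory that we need, here and later, is contained in Lemma \ref{core}, which we will prove last. The order of the quantifiers matters: the width $h$ must be given before the sets $W_n$ are known.

\begin{lemma}\label{core}
Assume that $\bbbb\leq\kappa<\nonm$, and let $h:\omega\longrightarrow\omega\setminus\{0\}$. Then there is a sequence $W$ of finite sets such that every collection of at most $\kappa$ many $h$-slaloms in $W$ is evaded by some selector for $W$.
\end{lemma}

Given a finite set $U$, an element $u\in U$ and $A\subseteq\{-1,1\}^U$, define
$$
v_u(A)=2^{-|U|}\sum_{\sigma\in A}\sigma(u).
$$
Observe that $|v_u(A)|\leq 1$ and that $v_u(\{-1,1\}^U)=0$. The point of the following estimate is that it does not depend on $U$.

\begin{lemma}\label{chain}
Let $U$ be a finite set, let $\CC$ be a chain of subsets of $\{-1,1\}^U$, and let $1\leq m<\omega$. Then there are at most $m^3$ elements $u\in U$ such that $|v_u(A)|>2/m$ for some $A\in\CC$.
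\end{lemma}
\begin{proof}
Let $d=2^{|U|}$. By enlarging $\CC$, we can assume that $\CC=\{A_0,\ldots,A_d\}$, where $|A_i|=i$. The functions $\sigma\mapsto\sigma(u)$ for $u\in U$ are orthonormal with respect to the uniform probability measure on $\{-1,1\}^U$. So Bessel's inequality gives
$$
\sum_{u\in U}v_u(A)^2\leq |A|/d\leq 1
$$
for every $A\subseteq\{-1,1\}^U$. In particular, each $A$ satisfies $|v_u(A)|>1/m$ for at most $m^2$ values of $u$. Therefore, the set
$$
S=\{u\in U:|v_u(A_{\lfloor jd/m\rfloor})|>1/m\text{ for some }j\in\{1,\ldots,m\}\}
$$
has size at most $m^3$.

Fix $u\in U\setminus S$ and $1\leq i\leq d$. Pick $j\in\{1,\ldots,m\}$ with $(j-1)d/m<i\leq jd/m$. Then $A_i$ is obtained from $A_{\lfloor jd/m\rfloor}$ by removing fewer than $d/m$ points, and the removal of one point changes $v_u$ by $1/d$. Hence $|v_u(A_i)|\leq 2/m$. Since $v_u(A_0)=0$, the proof is complete.
\end{proof}

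\begin{theorem}\label{injections}
Assume that $\bbbb\leq\kappa<\nonm$. Let $P$ be a set of at most $\kappa$ injections from $\omega$ to $\omega$. Then there is a conditionally convergent series $\sum_k a_k$ with the following properties:
\begin{itemize}
\item $\sum_k a_{p(k)}$ converges for every $p\in P$.
\item Every permutation in $P$ preserves $\sum_k a_k$.
\end{itemize}
\end{theorem}
\begin{proof}
We can assume that the identity belongs to $P$. Let $W$ be given by Lemma \ref{core} for $h(n)=8^n$. Fix an interval partition $\langle D_n:n\in\omega\rangle$ with $|D_n|=2^{|W_n|}$, and identify $D_n$ with $\{-1,1\}^{W_n}$ through a bijection $k\mapsto\sigma_k$. In this way, $v_u(A)$ is defined for $u\in W_n$ and $A\subseteq D_n$.

Given $p\in P$ and $t\in\omega$, let $p[t]=\{p(k):k<t\}$. Define
$$
S_p(n)=\{u\in W_n:|v_u(D_n\cap p[t])|>2^{1-n}\text{ for some }t\in\omega\}.
$$
For fixed $p$ and $n$, the sets $D_n\cap p[t]$ form a chain. Lemma \ref{chain} with $m=2^n$ thus shows that $S_p$ is an $h$-slalom in $W$. Let $w$ be a selector that evades $\{S_p:p\in P\}$, and let $N=\dom(w)$. For $k\in D_n$, set
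$$
a_k=\begin{cases}\sigma_k(w(n))/|D_n| & \text{if }n\in N,\\ 0 & \text{if }n\notin N.\end{cases}
$$
Since $\sum_{k\in D_n}|a_k|=1$ for every $n\in N$, we have $\sum_k|a_k|=\infty$.

Now fix $p\in P$. As $p$ is injective, for every $t\in\omega$ we have
$$
\sum_{k<t}a_{p(k)}=\sum_{n\in N}v_{w(n)}(D_n\cap p[t]).
$$
Consider the $n$-th term on the right as a function of $t$. It is bounded in absolute value by $1$. It is even bounded by $2^{1-n}$ whenever $w(n)\notin S_p(n)$, hence for almost all $n\in N$. Moreover, it is eventually equal to $v_{w(n)}(D_n\cap\ran(p))$. By dominated convergence, $\sum_k a_{p(k)}$ converges, and
$$
\sum_k a_{p(k)}=\sum_{n\in N}v_{w(n)}(D_n\cap\ran(p)).
$$
If $p$ is a permutation then every term on the right is $0$. This applies to the identity as well, so $\sum_k a_k$ is conditionally convergent and every permutation in $P$ preserves it.
\end{proof}

\begin{theorem}\label{mainrr}
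The equality $\rr=\nonm$ holds.
\end{theorem}
\begin{proof}
By Theorem \ref{knownrr}, we have $\bbbb\leq\rr\leq\nonm$. If the second inequality were strict, then Theorem \ref{injections} with $\kappa=\rr$ would contradict the definition of $\rr$.
\end{proof}

Two related cardinals have been studied. The \emph{subseries number} $\subs$ of \cite{subseries} is the least size of a family of infinite subsets of $\omega$ such that every conditionally convergent series diverges along some member of the family. The cardinal $\rr_{fi}$ of \cite{rearrangement} is the least size of a set of permutations such that every conditionally convergent series is rearranged by one of them to a different sum, either finite or infinite. These papers show that $\subs\leq\nonm$ and $\max\{\dddd,\rr\}\leq\rr_{fi}$.

\begin{corollary}\label{related}
We have $\subs\leq\max\{\bbbb,\subs\}=\rr$ and $\cofm\leq\rr_{fi}$.
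\end{corollary}
\begin{proof}
Let $\kappa=\max\{\bbbb,\subs\}$, so that $\kappa\leq\nonm$. If $\kappa<\nonm$, we get a contradiction by applying Theorem \ref{injections} to the increasing enumerations of the members of a family that witnesses $\subs$. Both statements now follow from Theorem \ref{mainrr}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{core}]
Fix a base $\BB$ of size $\bbbb$ for a non-meager filter. Given $B\in\BB$, let $0=b_0<b_1<\cdots$ enumerate $B\cup\{0\}$, and set $J^B_n=[b_n,b_{n+1})$. Let $W^B_n$ be the finite set of all words of length $h(n)$ whose blocks have domain contained in $J^B_n$. We claim that $W^B=\langle W^B_n:n\in\omega\rangle$ is as required for some $B\in\BB$.

Suppose not. Then for each $B\in\BB$ we can fix a collection $\Ss_B$ of at most $\kappa$ many $h$-slaloms in $W^B$ that no selector for $W^B$ evades. Let $B\in\BB$ and $S\in\Ss_B$. Each $S(n)$ consists of at most $h(n)$ words of length $h(n)$, and the intervals $J^B_n$ are pairwise disjoint. So, by Lemma \ref{merge}, there is $y_{B,S}\in 2^\omega$ such that:
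\begin{enumerate}
\item[$(\ast)$] For every $n\in\omega$, each word in $S(n)$ has a block that is extended by $y_{B,S}$.
\end{enumerate}
The set $Y=\{y_{B,S}:B\in\BB,\ S\in\Ss_B\}$ has size at most $\kappa$, hence it is meager. Let $\langle I_j:j\in\omega\rangle$ and $z$ be given by Theorem \ref{pattern} for $Y$.

Recursively choose an interval partition $\langle L_k:k\in\omega\rangle$ such that each $L_k$ contains at least $\max\{h(n):n\leq\min L_k\}$ of the intervals $I_j$. By Theorem \ref{filter}, some $B\in\BB$ is disjoint from infinitely many $L_k$. If $B\cap L_k=\varnothing$, then $L_k\subseteq J^B_n$ for some $n$, and $n\leq\min J^B_n\leq\min L_k$. Since each $J^B_n$ is finite, it follows that the set
$$
N=\{n\in\omega:J^B_n\text{ contains at least }h(n)\text{ of the intervals }I_j\}
$$
is infinite. For $n\in N$, let $w(n)$ be the word made of the blocks $z\upharpoonright I_j$, where $I_j$ ranges over the first $h(n)$ such intervals.

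Then $w$ is a selector for $W^B$, so there is $S\in\Ss_B$ such that $w(n)\in S(n)$ for infinitely many $n\in N$. For each of these $n$, condition $(\ast)$ yields $I_j\subseteq J^B_n$ such that $y_{B,S}\upharpoonright I_j=z\upharpoonright I_j$. Thus $y_{B,S}$ agrees with $z$ on infinitely many $I_j$, contrary to the choice of $z$.
\end{proof}

\section{Normed barrelled spaces}

In this section we prove Theorem \ref{mainbarrelled}, by way of a quantitative form of the Josefson--Nissenzweig theorem (Theorem \ref{fast}). Given a normed space $X$, say that $\Phi\subseteq X^\ast$ is \emph{rich} if it satisfies the following conditions:
\begin{itemize}
\item $\Phi$ contains a weak$^\ast$ null sequence.
\item There is a constant $C$ such that, for every finite set $U$, one can find $\varphi_u\in\Phi$ for $u\in U$ with $\sum_{u\in U}\varphi_u(x)^2\leq C\|x\|^2$ for all $x\in X$.
\end{itemize}
Clearly, scalar multiples of rich sets are rich.

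\begin{lemma}\label{diagonal}
Let $X$ be a normed space, and let $\Phi_n\subseteq X^\ast$ be rich for $n\in\omega$. Assume that $A\subseteq X$ and $|A|<\nonm$. Then there are an infinite $N\subseteq\omega$ and $\varphi_n\in\Phi_n$ for $n\in N$ such that each $x\in A$ satisfies $|\varphi_n(x)|\leq 1$ for almost all $n\in N$.
\end{lemma}
\begin{proof}
First suppose that $|A|<\bbbb$. Fix a weak$^\ast$ null sequence $\langle\psi_{n,i}:i\in\omega\rangle$ in each $\Phi_n$. For $x\in A$, pick $g_x\in\omega^\omega$ such that $|\psi_{n,i}(x)|\leq 1$ whenever $i\geq g_x(n)$. Let $g$ be such that $g_x\leq^\ast g$ for all $x\in A$. Then $N=\omega$ and $\varphi_n=\psi_{n,g(n)}$ work.

Now suppose that $|A|\geq\bbbb$. Let $C_n$ be a constant witnessing that $\Phi_n$ is rich, and pick a positive integer $h(n)\geq nC_n$. Let $W$ be given by Lemma \ref{core} for $h$ and $\kappa=|A|$. Choose $\varphi_{n,u}\in\Phi_n$ for $u\in W_n$ so that $\sum_{u\in W_n}\varphi_{n,u}(x)^2\leq C_n\|x\|^2$ for all $x\in X$. Given $x\in A$, set
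$$
S_x(n)=\{u\in W_n:|\varphi_{n,u}(x)|>1\}
$$
if $n\geq\|x\|^2$, and $S_x(n)=\varnothing$ otherwise. In the first case $|S_x(n)|\leq C_n\|x\|^2\leq h(n)$, so $S_x$ is an $h$-slalom in $W$. Take a selector $w$ that evades $\{S_x:x\in A\}$. Then $N=\dom(w)$ and $\varphi_n=\varphi_{n,w(n)}$ work.
\end{proof}

The next lemma repackages two classical theorems. The use of Dvoretzky's theorem in this context is due to Sobota \cite{sobotaremark}.

\begin{lemma}\label{sphere}
If $X$ is an infinite-dimensional normed space then the unit sphere of $X^\ast$ is rich.
\end{lemma}
\begin{proof}
The Josefson--Nissenzweig theorem (see \cite[Chapter XII]{diestel}), applied to the completion of $X$, says that the unit sphere of $X^\ast$ contains a weak$^\ast$ null sequence. Now let $U$ be a finite set. Since $X^\ast$ is infinite-dimensional, Dvoretzky's theorem \cite{dvoretzky} gives a linear map $T:\ell_2(U)\longrightarrow X^\ast$ such that $\|a\|_2\leq\|Ta\|\leq 2\|a\|_2$ for all $a$. Let $\varphi_u=Te_u/\|Te_u\|$, where $e_u$ for $u\in U$ are the standard unit vectors. Then
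$$
\sum_{u\in U}\varphi_u(x)^2\leq\sum_{u\in U}(Te_u)(x)^2=\sup_{\|a\|_2\leq 1}(Ta)(x)^2\leq 4\|x\|^2
$$
for every $x\in X$.
\end{proof}

\begin{theorem}\label{fast}
Let $X$ be an infinite-dimensional normed space, and let $\varepsilon_k>0$ for $k\in\omega$. Assume that $A\subseteq X$ and $|A|<\nonm$. Then there are $\varphi_k\in X^\ast$ of norm $1$ for $k\in\omega$ such that each $x\in A$ satisfies $|\varphi_k(x)|\leq\varepsilon_k$ for almost all $k$.
\end{theorem}
\begin{proof}
We can assume that the numbers $\varepsilon_k$ decrease. By Lemma \ref{sphere}, the sets $\Phi_n=\{\psi\in X^\ast:\|\psi\|=1/\varepsilon_n\}$ are rich. Let $N=\{n_0<n_1<\cdots\}$ and $\psi_n\in\Phi_n$ for $n\in N$ be given by Lemma \ref{diagonal}. Since $\varepsilon_{n_k}\leq\varepsilon_k$, it suffices to set $\varphi_k=\varepsilon_{n_k}\psi_{n_k}$.
\end{proof}

\begin{theorem}\label{mainbarrelled}
The least dimension of an infinite-dimensional normed barrelled space is $\nonm$. It is attained by a dense subspace of every infinite-dimensional separable Banach space.
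\end{theorem}
\begin{proof}
Let $E$ be an infinite-dimensional normed space with an algebraic basis $A$ of size less than $\nonm$. Apply Theorem \ref{fast} with $\varepsilon_k=1/(k+1)$. The functionals $(k+1)\varphi_k$ are bounded at each point of $A$, hence at each point of $E$, while their norms tend to infinity. So $E$ is not barrelled.

The upper bound is the one of \cite{brianstuart}, and we include the short argument. Let $X$ be an infinite-dimensional separable Banach space, and let $E$ be the span of a non-meager subset of $X$ of size $\nonm$. Proper closed subspaces are nowhere dense, so $E$ is dense and $E^\ast=X^\ast$. By the Banach--Steinhaus theorem, a sequence in $X^\ast$ that is pointwise bounded on a non-meager set is bounded in norm. So $E$ is barrelled.
\end{proof}

\section{Applications to quotients and Boolean algebras}

The separable quotient problem asks whether every infinite-dimensional Banach space has an infinite-dimensional separable quotient. Saxon and S\'anchez Ruiz \cite{ssr2} gave a positive answer for spaces of density less than $\bbbb$, and Theorem \ref{knownbarrelled} yields the same for density less than $\covn$. Both results are contained in the following one.

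\begin{corollary}\label{quotient}
Every infinite-dimensional Banach space $X$ with $\dens(X)<\nonm$ has an infinite-dimensional separable quotient.
\end{corollary}
\begin{proof}
By a theorem of Saxon and Wilansky \cite{saxonwilansky}, it is enough to find a dense subspace of $X$ that is not barrelled. By Theorem \ref{mainbarrelled}, the span of any dense set of size $\dens(X)$ is such a subspace.
\end{proof}

According to the recent preprint \cite{openai}, it is consistent that the problem has a counterexample of density $\omega_1$. So the strict inequality in Corollary \ref{quotient} cannot be relaxed in $\ZFC$.

The next theorem is due to Johnson and Rosenthal \cite{johnsonrosenthal} when $X$ is separable. By an \emph{$\ell_1$-sequence} we mean a sequence equivalent to the unit vector basis of $\ell_1$.

\begin{theorem}\label{czero}
Let $X$ be a Banach space with $\dens(X)<\nonm$. If $X^\ast$ contains an $\ell_1$-sequence then it contains a weak$^\ast$ null one. In this case, $c_0$ is isomorphic to a quotient of $X$.
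\end{theorem}
\begin{proof}
A weak$^\ast$ null $\ell_1$-sequence defines an operator from $X$ to $c_0$ whose adjoint is bounded below, and such an operator is onto. So we only need to prove the first statement. Hagler and Johnson \cite{haglerjohnson} showed that it holds for every Banach space $X$ that contains no $\ell_1$-sequence (see also \cite[Chapter XII]{diestel}). Hence we can assume that $X$ has a closed subspace $Z$ isomorphic to $\ell_1$.

We begin by embedding $L_1[0,1]$ in $X^\ast$, following Pe{\l}czy\'nski \cite{pelczynski}. There is a bounded operator from $Z$ onto $C[0,1]$. Since $L_\infty[0,1]$ is injective, it extends to a bounded operator $T:X\longrightarrow L_\infty[0,1]$. Define $R:L_1[0,1]\longrightarrow X^\ast$ by $(Rg)(x)=\int_0^1 g\cdot Tx$. By the open mapping theorem, the image under $T$ of some ball contains the unit ball of $C[0,1]$. It follows that $R$ is an isomorphic embedding.

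Fix pairwise disjoint intervals $\Delta_n\subseteq[0,1]$ of length $\lambda_n>0$. Let $r_{n,i}$ for $i\in\omega$ be the Rademacher functions of $\Delta_n$, extended by $0$ outside of $\Delta_n$, and let $g_{n,i}=r_{n,i}/\lambda_n$. Bessel's inequality for the normalized Lebesgue measure on $\Delta_n$ gives
$$
\sum_{i\in\omega}(Rg_{n,i})(x)^2\leq\|Tx\|_\infty^2\leq\|T\|^2\|x\|^2
$$
for every $x\in X$. Therefore each $\Phi_n=\{(n+1)Rg_{n,i}:i\in\omega\}$ is rich.

Apply Lemma \ref{diagonal} to a dense set $A\subseteq X$ of size $\dens(X)$. We obtain an infinite $N\subseteq\omega$ and $i_n$ for $n\in N$ such that the bounded sequence $\langle Rg_{n,i_n}:n\in N\rangle$ tends to $0$ at each point of $A$. Hence this sequence is weak$^\ast$ null. It is an $\ell_1$-sequence, because the functions $g_{n,i_n}$ are disjointly supported unit vectors of $L_1[0,1]$.
\end{proof}

A Banach space $X$ is \emph{Grothendieck} if every weak$^\ast$ convergent sequence in $X^\ast$ converges weakly.

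\begin{corollary}\label{grothendieck}
Every Grothendieck space $X$ with $\dens(X)<\nonm$ is reflexive.
\end{corollary}
\begin{proof}
Otherwise, $X^\ast$ contains a bounded sequence with no weakly convergent subsequence. A weakly Cauchy subsequence would converge weak$^\ast$, hence weakly, so there is none. By Rosenthal's $\ell_1$ theorem (see \cite[Chapter XI]{diestel}), $X^\ast$ contains an $\ell_1$-sequence. By Theorem \ref{czero}, it contains a weak$^\ast$ null one. This is a contradiction, since an $\ell_1$-sequence is never weakly null.
\end{proof}

Let $\mathbb{A}$ be a Boolean algebra with Stone space $K$. We say that $\mathbb{A}$ has the \emph{Grothendieck property} if $C(K)$ is Grothendieck. It has the \emph{Nikodym property} if every sequence in $C(K)^\ast$ that is bounded at the characteristic function of each clopen set is bounded in norm. The lower bounds for the size of such algebras that come from \cite{sobotanikodym} and \cite{sobotazdomskyy} are the splitting number, $\covn$, $\covm$ and, for the Nikodym property, $\bbbb$. Apart from $\covm$, all of these are at most $\nonm$.

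\begin{corollary}\label{algebras}
If an infinite Boolean algebra $\mathbb{A}$ has the Nikodym property or the Grothendieck property, then $|\mathbb{A}|\geq\nonm$.
\end{corollary}
\begin{proof}
The characteristic functions of the clopen sets span a dense subspace $E$ of $C(K)$, whose dimension is infinite and at most $|\mathbb{A}|$. The Nikodym property says that $E$ is barrelled, so Theorem \ref{mainbarrelled} applies. For the Grothendieck property, use Corollary \ref{grothendieck} and the fact that $C(K)$ is not reflexive.
\end{proof}

\section{Arbitrary Banach spaces}

We now drop the assumption of separability from the second part of Theorem \ref{mainbarrelled}. Given an infinite-dimensional Banach space $X$, let $\delta(X)$ be the least dimension of a dense barrelled subspace of $X$. Let $\cof([\kappa]^\omega)$ be the least size of a family of countable subsets of $\kappa$ such that every countable subset of $\kappa$ is contained in one of them. A \emph{fundamental biorthogonal system} in $X$ is a family of pairs $(x_i,\varphi_i)\in X\times X^\ast$ such that $\varphi_i(x_i)=1$, $\varphi_i(x_j)=0$ for $i\neq j$, and the vectors $x_i$ span a dense subspace. The upper bound below is due to Brian and Stuart \cite{brianstuart}.

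\begin{theorem}\label{arbitrary}
Let $X$ be an infinite-dimensional Banach space, and let $\kappa=\dens(X)$. Then
$$
\kappa\cdot\nonm\leq\delta(X)\leq\cof([\kappa]^\omega)\cdot\nonm.
$$
The second inequality is an equality in each of the following cases:
\begin{enumerate}
\item\label{small} $\cof([\kappa]^\omega)\leq\kappa$, which holds whenever $\kappa<\aleph_\omega$.
\item\label{singular} $\kappa$ has countable cofinality and $\cof([\kappa]^\omega)=\kappa^+$.
\item\label{system} $X$ has a fundamental biorthogonal system.
\end{enumerate}
\end{theorem}
\begin{proof}
The density of an infinite-dimensional normed space is at most its dimension. Together with Theorem \ref{mainbarrelled}, this gives the first inequality.

For the second one, fix a dense $D\subseteq X\setminus\{0\}$ of size $\kappa$ and a cofinal family $\CC$ of countably infinite subsets of $D$ with $|\CC|=\cof([\kappa]^\omega)$. For $C\in\CC$, let $X_C$ be the closed span of $C$, and pick a non-meager subset $Y_C$ of $X_C$ of size $\nonm$. The span $E$ of all the sets $Y_C$ is dense in $X$. Given a sequence in $X^\ast$, there is $C\in\CC$ such that restricting to $X_C$ changes the norm of none of its terms. If the sequence is pointwise bounded on $E$, it is therefore bounded in norm, by the Banach--Steinhaus theorem in $X_C$. So $E$ is barrelled.

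Case (\ref{small}) is now clear, and it includes $\kappa=\omega$. So assume that $\kappa>\omega$, and let $E$ be a dense subspace of $X$ with an algebraic basis $A$ such that $|A|<\cof([\kappa]^\omega)$. In each remaining case we will find $\psi_n\in X^\ast$ with $\|\psi_n\|=n+1$ such that every $x\in A$ satisfies $\psi_n(x)=0$ for almost all $n$. This will show that $E$ is not barrelled.

In case (\ref{singular}), write $A$ as an increasing union of sets $A_n$ of size less than $\kappa$. The span of $A_n$ is not dense, so we can choose $\psi_n$ vanishing on $A_n$.

In case (\ref{system}), the system has at least $\kappa$ members, and each $x\in X$ is annihilated by all but countably many of its functionals. Index $\kappa$ of these functionals injectively as $\varphi_s$ for $s\in\kappa^{<\omega}$. For $x\in A$, the set $c_x=\bigcup\{\ran(s):\varphi_s(x)\neq 0\}$ is countable. Since $|A|<\cof([\kappa]^\omega)$, there is $\eta\in\kappa^\omega$ such that $\ran(\eta)\nsubseteq c_x$ for all $x\in A$. Then each $x\in A$ satisfies $\varphi_{\eta\upharpoonright n}(x)=0$ for almost all $n$, so we can let $\psi_n$ be a suitable multiple of $\varphi_{\eta\upharpoonright n}$.
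\end{proof}

\section{Open questions}

Our first question is whether Corollary \ref{related} determines $\rr_{fi}$.

\begin{question}
Is $\cofm<\rr_{fi}$ consistent?
\end{question}

Theorem \ref{mainbarrelled} shows that the proof of Corollary \ref{quotient} cannot reach beyond $\nonm$. We do not know whether the corollary itself is optimal in every model.

\begin{question}
Assume that $\nonm=\omega_1$. Must there be a Banach space of density $\omega_1$ with no infinite-dimensional separable quotient?
\end{question}

If $0^\sharp$ does not exist then, by Jensen's covering theorem, every infinite cardinal falls under case (\ref{small}) or case (\ref{singular}) of Theorem \ref{arbitrary}. A consistent negative answer to our last question would therefore require large cardinals.

\begin{question}
Does $\delta(X)=\cof([\dens(X)]^\omega)\cdot\nonm$ hold for every infinite-dimensional Banach space $X$?
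\end{question}

\end{document}
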